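\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\pa}{\partial}
\newcommand{\tpa}{\overline\partial}
\newcommand{\rs}{\tilde r}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Lb}{\underline L}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\sa}{\mathsf a}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[The weak null condition on subextremal Kerr]{The weak null condition on subextremal Kerr backgrounds: quasilinear systems and sharp asymptotics}
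\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove small data global existence for a quasilinear system with weak null structure on every Kerr background with $|a|<M$, and we find the leading term of the solution. Near the black hole this term is $c/t$, where $c$ is an explicit quadratic expression in the radiation field. If the null condition fails, the rate $1/t$ is attained.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Small solutions of a quadratic wave equation in $\R^{1+3}$ may blow up \cite{J}, but they are global under the null condition \cite{Ch,K}. Einstein's equations in wave coordinates satisfy only the weak null condition of Lindblad and Rodnianski \cite{LR1,LR2}, and the price is slower decay. Lindblad \cite{L17} showed that the radiation creates a tail of size $1/t$ inside the light cone, and computed it. Sharp asymptotics for weak null models on Minkowski space were recently found by Luk--Oh--Yu \cite{LOY} and Dong--Ma--Ma--Yuan \cite{DMMY}.

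Linear waves on Kerr decay for $|a|\ll M$ \cite{TT,AB} and, by work of Dafermos, Rodnianski and Shlapentokh-Rothman \cite{DRS}, for all $|a|<M$. Under the null condition, global existence was proved by Luk \cite{Luk} for small $a$. It was proved in the full range by Dafermos, Holzegel, Rodnianski and Taylor \cite{DHRT1,DHRT2}, who also allow spatially localized quasilinear terms. Scalar quasilinear equations with small $a$ are treated in \cite{LT1,LT2}. Ma and Szeftel \cite{MaS} obtained energy and Morawetz estimates for metrics that approach subextremal Kerr sufficiently fast.

Hintz \cite{Hi1} has developed a general linear theory on dynamical Kerr-like spacetimes, with applications to power nonlinearities, null forms and localized quasilinear terms. That theory may offer another route to some of our linear estimates, but we do not use it. Proofs of the nonlinear stability of subextremal Kerr have been given by Hintz \cite{Hi2} and Szeftel \cite{Sz}. They rely on the particular structure of Einstein's equations, which the systems below do not have.

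\subsubsection*{The quasilinear Einstein model}
Lindblad and Tohaneanu \cite{LT3} introduced the system
\begin{equation}\label{model}
\Box_{g[\phi]}\phi_{\mu\nu}=P[\pa_\mu\phi,\pa_\nu\phi]+Q_{\mu\nu}[\pa\phi,\pa\phi],\qquad g^{\alpha\beta}[\phi]=g_K^{\alpha\beta}+H^{\alpha\beta}[\phi].
\end{equation}
Here $g_K$ is the Kerr metric, the $Q_{\mu\nu}$ are null forms, $P$ does not involve $\phi_{\Lb\Lb}$, and $H$ is linear in $\phi$ with $H^{\Lb\Lb}=0$. For $H=0$, $|a|\ll M$ and small compactly supported data, they proved global existence and the bound $|\phi|\lesssim t^{-1+\delta}\la t-\rs\ra^{-\delta}$. The case $H\ne0$ is proposed there in a remark. We treat \eqref{model} with its quasilinear term, for all $|a|<M$, and determine the asymptotics.

We use the coordinates $(t,x)$ of Section \ref{s:kerr}, which are regular at the horizon. Write $x=\rs\omega$ with $\rs=|x|$, and
\[
u=t-\rs,\qquad \sigma=u/t,\qquad \ell=\log(e/\sigma),\qquad \tpa_j=\pa_j+\omega_j\pa_t .
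\]
The data are posed at $t=t_0$ and supported in $\rs\le R_0$. The origin of time is arbitrary, so we take $t_0$ large enough that the causal future $\mathcal J$ of this set lies in $\{u\ge2\}$. The letter $Z$ stands for the translations $\pa$, the rotations $\Omega$ and the scaling field $S=t\pa_t+\rs\pa_{\rs}$. We write $f\in S^Z(m)$ if $|Z^jf|\le C_jm$ on $\{u\geq1\}$ for all $j$.

Let $\phi$ take values in a finite dimensional Euclidean space $V$. We study
\begin{equation}\label{sys}
\Box_K\phi+H^{\alpha\beta}[\phi]\,\pa_\alpha\pa_\beta\phi=B[\Pi\pa_t\phi,\Pi\pa_t\phi]+Q,\qquad (\phi,\pa_t\phi)|_{t=t_0}=(\phi_0,\phi_1),
\end{equation}
under the following assumptions, in which $u_\alpha=\pa_\alpha u$.
\begin{itemize}
\item[(A1)] $H^{\alpha\beta}=H^{\beta\alpha}$ are linear forms on $V$ with coefficients in $S^Z(1)$, and $H^{\alpha\beta}u_\alpha u_\beta$ has coefficients in $S^Z(\sigma)$.
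\item[(A2)] $\Pi(\omega)$ is a smooth family of orthogonal projections of $V$. The map $B:V\times V\to V$ is symmetric and bilinear with coefficients in $S^Z(1)$, and $\Pi B=0$.
\item[(A3)] $Q$ is a finite sum of terms $c\,\pa\phi\,\tpa\phi$, $\ c\,\sigma\pa\phi\,\pa\phi$, $\ c\,r^{-1}\phi\,\pa\phi$ and $c\,\phi\,\pa\phi\,\pa\phi$. Each $c(t,x,\phi)$ belongs to $S^Z(1)$, together with its $\phi$-derivatives, uniformly for small $\phi$.
\end{itemize}

To recover \eqref{model}, let $V$ be the symmetric tensors and let $\Pi$ project onto the orthogonal complement of $du\otimes du$. Then $\Pi\phi$ consists of the good components $\phi_{TU}$ of \cite{LT3}. Since $\pa_\mu=u_\mu\pa_t+\tpa_\mu$ with $\tpa_0=0$, we may take $B=(du\otimes du)P$. If $\pa H\in S^Z(r^{-1})$, as for the coefficients $H(x/t)$ of \cite{LT3}, the first order terms of $\Box_{g[\phi]}-\Box_K$ have the form (A3). This uses (A1) and $g_K^{\alpha\beta}u_\alpha u_\beta=O(r^{-2})$.

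\subsubsection*{Main results}

\begin{theorem}\label{thm1}
Let $|a|<M$, assume {\rm(A1)--(A3)}, and fix $R_0$, $k\geq0$ and $\delta>0$. There are $N$ and $\epsilon_0>0$ with the following property. If the data are smooth, supported in $\rs\le R_0$, and $\epsilon:=\|(\phi_0,\phi_1)\|_{H^{N+1}\times H^N}\le\epsilon_0$, then \eqref{sys} has a global smooth solution, supported in $u\ge2$. It satisfies
\begin{equation}\label{bounds}
|Z^{\le k}\phi|\lesssim\frac{\epsilon\,\ell}{t},\qquad
|\pa Z^{\le k}\phi|\lesssim\frac{\epsilon\,\ell}{tu}+\frac{\epsilon}{ru^{2-\delta}},\qquad
|\pa Z^{\le k}(\Pi\phi)|\lesssim\frac{\epsilon}{ru}.
\end{equation}
\end{theorem}

For the asymptotics, $B$ must have a limit at null infinity. This is the case when the coefficients of $P$ in \eqref{model} are smooth functions of $x/t$.

\begin{theorem}\label{thm2}
Suppose in addition that $B-B_\infty(\omega)\in S^Z(\sigma)$ for some smooth $B_\infty$. Then $U(u,\omega)=\lim_{t\to\infty}\rs\,\Pi\pa_t\phi$ exists for fixed $(u,\omega)$, and $|U|\lesssim\epsilon/u$. Put
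\[
b=B_\infty[U,U],\qquad c=-\frac1{4\pi}\int_1^\infty\!\!\int_{\Sp}b\,d\omega\,du .
\]
\begin{itemize}
\item[(i)] Uniformly for $u\geq1$,
\begin{equation}\label{asym}
\phi(t,x)=-\frac1{4\pi}\int_1^u\!\!\int_{\Sp}\frac{b(u',\omega')}{t-u'-x\cdot\omega'}\,d\omega'du'+O\Big(\frac{\epsilon}{t\,u^{1-\delta}}\Big).
\end{equation}
\item[(ii)] For bounded $r$ we have $\phi=c/t+O(\epsilon t^{-2+\delta})$. For fixed $(u,\omega)$ we have $\rs\phi/\log t\to-\frac12\int_1^ub(u',\omega)\,du'$. Everywhere, $|\Pi\phi|\lesssim\epsilon/t$.
\item[(iii)] $c=c_2(\phi_0,\phi_1)+O(\epsilon^3)$ for a bounded $V$-valued quadratic form $c_2$. If $B_\infty[\Pi\,\cdot,\Pi\,\cdot]\not\equiv0$ and $R_0$ is large enough, then $c_2\not\equiv0$.
\end{itemize}
\end{theorem}

Under the hypotheses of (iii), $c\neq0$ for all small nonzero multiples of an open dense set of data. For these data both the power of $t$ and the logarithm in the first bound of \eqref{bounds} are attained. For \eqref{model}, $c_{00}$ is $-1/4\pi$ times the integral of $P[U,U]$ over null infinity. If $P$ is definite on the good components, the size of the tail is therefore comparable to the energy they radiate. The integral in \eqref{asym} is the one found in \cite{L17} near Minkowski space, and the black hole affects it only through $U$.

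We keep two restrictions of \cite{LT3}, namely compact support and the condition on $H^{\Lb\Lb}$. We prove nothing for $|a|=M$.

\subsubsection*{Outline of the proof}
By Theorem \ref{thm2} the metric perturbation is in general no smaller than $\epsilon/t$ at the trapped set. This is not integrable, and for large $a$ the trapped set meets the ergoregion. The main new step is an energy estimate for such metrics which loses no derivatives and allows a fixed polynomial growth. It rests on an explicit function that is positive and nonincreasing along all future null geodesics. This function is a smoothed maximum of the Killing energy and a small multiple of the radial momentum in ingoing coordinates. It extends the red-shift monotonicity \cite{DR,V} to the entire region of small or negative energy. We quantize it with errors of arbitrarily low order, and control these by \cite{DRS}. Using the linear theory only for lower order terms is the strategy of \cite{DHRT1,DHRT2,MaS}.

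Section 2 collects the linear input, and Section 3 proves the energy estimate. Section 4 contains pointwise estimates, which follow the scheme of \cite{MTT,LT3}. Section 5 closes the bootstrap argument and Section 6 derives the asymptotics.

\section{The Kerr background and local energy decay}

\subsection{Coordinates}\label{s:kerr}
Let $\Delta=r^2-2Mr+a^2$, $\rho^2=r^2+a^2\cos^2\theta$ and $r_+=M+\sqrt{M^2-a^2}$. In ingoing coordinates $(v,r,\theta,\varphi)$,
\begin{equation}\label{dual}
\rho^2g_K^{-1}(\xi,\xi)=\Delta\xi_r^2+2\xi_r\big((r^2+a^2)\xi_v+a\xi_\varphi\big)+\xi_\theta^2+\big(a\sin\theta\,\xi_v+\xi_\varphi/\sin\theta\big)^2 .
\end{equation}
Put $t=v-\mu(r)$. We take $\mu'=1$ for $r\le r_+$, $\mu'=(r^2+a^2)/\Delta$ for large $r$, and $\mu'$ between these values otherwise. By \eqref{dual}, $dt$ is timelike. We shift $\varphi$ by a function of $r$ so that it is the Boyer--Lindquist angle for large $r$. Let $\rs$ be an increasing function of $r$, equal to $r$ for small $r$ and to the tortoise coordinate $\mu(r)$ for large $r$. Fix $r_e\in(M,r_+)$ and set
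\[
\M=\{t\ge t_0,\ r\ge r_e\},\qquad \D=\M\cap\{u\ge1\}.
\]
The boundary $r=r_e$ is spacelike and carries no boundary condition.

From now on $\delta>0$ is small, and $\Box=-\pa_t^2+\Delta_x$. Let $\cL=\Lambda\Box_K$, where $\Lambda>0$ is stationary and equals $\Delta\rho^2/(r^2+a^2)^2$ for large $r$. For large $r$ we then have, with $\varrho^2=r^2+a^2$,
\[
\cL=-\pa_t^2+\varrho^{-2}\pa_{\rs}\varrho^2\pa_{\rs}+\varrho^{-4}\big(\Delta\Delta_{\Sp}+\Delta a^2\sin^2\theta\,\pa_t^2-4Mar\,\pa_t\pa_\varphi-a^2\pa_\varphi^2\big).
\]
Since $\rs-r=O(\log r)$, it follows that on all of $\M$
\begin{equation}\label{Lform}
\cL=\Box+c(r)\Delta_{\Sp}+S^Z(r^{-2+\delta})\,\pa^{\le1}\pa,\qquad c\in S^Z(r^{-3+\delta}).
\end{equation}
We also use $\cP=\sqrt{|g_K|}\,\Box_K=\pa_\mu G^{\mu\nu}\pa_\nu$. It is symmetric for $dt\,dx$, and $G$ differs from the Minkowski metric by $S^Z(r^{-1+\delta})$. Norms without a subscript are those of $L^2(\M,dt\,dx)$.

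\subsection{Local energy estimates}
Define
\[
\|\psi\|_{LE^s}=\|r^{-\frac12-\delta}\pa^{\le s}\pa\psi\|+\|r^{-\frac32-\delta}\psi\|,\qquad
\|f\|_{LE^{*,s}}=\|r^{\frac12+\delta}\pa^{\le s}f\|.
\]
We use two known results.

The first is \cite[Theorems 3.1, 3.2 and Corollary 3.1]{DRS}. If $\Box_K\psi=0$ with compactly supported data, then for $s\ge1$
\begin{equation}\label{drs1}
\sup_t\|\pa^{\le s}\pa\psi(t)\|_{L^2}+\|\psi\|_{LE^{s-1}}\lesssim\|\pa^{\le s}\pa\psi(t_0)\|_{L^2}.
\end{equation}
If the data are supported in $r\le R$, then for some $n$
\begin{equation}\label{drs2}
\sup_{r\le R}|\psi(t,x)|\lesssim_R\la t-t_0\ra^{-7/5}\|(\psi,\pa_t\psi)(t_0)\|_{H^{n+1}\times H^n}.
\end{equation}
These are stated in \cite{DRS} for $r\ge r_+$. They extend to $r\ge r_e$ in the standard way, by the red-shift estimates \cite{DR} and the energy inequality for the time function $-r$.

The second is local energy decay for small long range perturbations of $\Box$ on $\R^{1+3}$ \cite{MS,MT}. Let $\widetilde\cL=\Box+\chi(r/R)(\cL-\Box)$, where $\chi$ cuts off to large arguments and $R$ is large. Then forward solutions satisfy
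\begin{equation}\label{far}
\sup_t\|\pa^{\le s}\pa\psi(t)\|_{L^2}+\|\psi\|_{LE^s}\lesssim\|\widetilde\cL\psi\|_{LE^{*,s}} .
\end{equation}

\begin{lemma}\label{l:lin}
There is $n_0$, independent of $s$, such that the forward solution of $\cL\psi=f_1+f_2$, with sources vanishing near $t=t_0$, satisfies
\begin{align}
\sup_t\|\pa^{\le s}\pa\psi(t)\|_{L^2}+\|\psi\|_{LE^s}&\lesssim\|\pa^{\le s+n_0}f_1\|_{L^1L^2}+\|f_2\|_{LE^{*,s+n_0}},\label{le}\\
\|t^{-\frac32}\pa^{\le s}\pa\psi\|+\|t^{-1}\psi\|_{LE^s}&\lesssim\|t^{-\frac12}\pa^{\le s+n_0}f_1\|+\|t^{-1}f_2\|_{LE^{*,s+n_0}}.\label{lew}
\end{align}
\end{lemma}

\begin{proof}
For $f_2=0$, \eqref{le} follows from \eqref{drs1} and Duhamel's formula. Let $f_1=0$. Solve $\widetilde\cL\psi_1=\zeta f_2$, where $\zeta$ cuts off to the region in which $\widetilde\cL=\cL$, and subtract $\zeta\psi_1$ from $\psi$. By \eqref{far}, this reduces matters to sources supported in some region $r\le R'$.

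Interpolate the solution operator between \eqref{drs2}, with weight $5/6$, and the energy bound in \eqref{drs1}. For data supported in $r\le R'$, the $H^{s+1}(r\le R')$ norm of the solution then decays like $\la t-t_0\ra^{-7/6}$, with a loss of derivatives independent of $s$. By Duhamel's formula and Young's inequality, $\psi$ and its time derivatives are bounded in $L^2_tH^{s+1}(r\le R')$. Applying \eqref{far} to $\zeta\psi$ completes the proof of \eqref{le}.

For \eqref{lew}, split the sources into pieces supported in $t\approx2^j$, and let $c_j$ be the right side of \eqref{lew} for the $j$th piece. The corresponding solution vanishes for $t\ll2^j$. By \eqref{le}, it contributes $O(2^{j-i}c_j)$ to the left side over $t\approx2^i$. Schur's test gives \eqref{lew}.
\end{proof}

\subsection{Vector fields}
Put $\kappa=2n_0+3$. We give $\pa$, $\Omega$ and $S$ the weights $1$, $\kappa$ and $2\kappa$. A product $\Omega^jS^l$ of total weight $|I|$ is written $\Gamma^I$. For $\beta=(\alpha,I)$ set
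\[
w_\beta=\pa^\alpha\Gamma^Iw,\qquad |\beta|=|\alpha|+|I|,\qquad |w|_k=\sum_{|\beta|\le k}|w_\beta|.
\]
The letter $n$ denotes a loss of derivatives. It may grow from line to line, but never depends on $k$ or $N$.

We have $\Box S=(S+2)\Box$, and $\Omega$ commutes with $\Box$ and $c(r)\Delta_{\Sp}$. Moreover $c(r)\Delta_{\Sp}\in S^Z(r^{-2+\delta})\pa\Omega$. With $\hat\Gamma^I=\Omega^j(S+2)^l$, formula \eqref{Lform} therefore gives
\begin{gather}
\cL\Gamma^Iw-\hat\Gamma^I\cL w\in\sum_{|J|\le|I|-\kappa}S^Z(r^{-2+\delta})\,\pa^{\le1}\pa\,\Gamma^Jw,\label{comm}\\
|(\cL-\Box)w|_k\lesssim r^{-2+\delta}|\pa w|_{k+n}.\label{diff}
\end{gather}
Apply \eqref{le} to $\Gamma^Iw$ with $s=k-|I|$, and use \eqref{comm} and induction on $|I|$. For forward solutions this yields
\begin{equation}\label{leZ}
\sup_t\big\||\pa w|_k\big\|_{L^2_x}+\big\|r^{-\frac12-\delta}(|\pa w|_k+r^{-1}|w|_k)\big\|\lesssim\big\|r^{\frac12+\delta}|\cL w|_{k+n_0}\big\|.
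\end{equation}

Let $\lambda=\rs\sigma$. On $\D$ we have $1\lesssim\lambda\approx\min(r,u)$, $\ r^{-1}\lesssim\sigma$ and $\ell\lesssim\sigma^{-1/4}$. Write $L=\pa_t+\pa_{\rs}$ and $\Lb=\pa_t-\pa_{\rs}$. Since $L=t^{-1}S+\sigma\pa_{\rs}$,
\begin{equation}\label{good}
|\tpa w|\lesssim\sigma|\pa w|+r^{-1}|Zw|,\qquad [Z,\tpa]\in S^Z(1)\tpa+S^Z(\sigma)\pa .
\end{equation}
We call a function \emph{admissible} if it is smooth on $\M$ and vanishes for $u\le1$ and near $t=t_0$. Integration by parts in $\rs$ gives, for admissible $w$, the Hardy inequality
\begin{equation}\label{hardy}
\|w/\lambda\|_{L^2_x}\lesssim\|w/r\|_{L^2_x}+\|w/u\|_{L^2_x}\lesssim\|\pa_{\rs}w\|_{L^2_x}.
\end{equation}

\section{Energy estimates for slowly decaying perturbations}

\subsection{A monotone multiplier}
Let $p=G^{\mu\nu}\xi_\mu\xi_\nu$, with Hamilton field $H_p$. The characteristic set is $\cC=\cC_+\cup(-\cC_+)$, where $H_pt>0$ on $\cC_+$.

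Let $\Psi_c^m$ be the pseudodifferential operators of order $m$ on $\R^4$ which commute with time translations, and whose kernels are supported near the diagonal and over a compact subinterval of $r_e<r<R$. Here $R$ is large. In this section $\|\cdot\|_s$ is the spacetime $H^s$ norm over $r_e<r<R$. We use the Weyl calculus \cite[Chapter 18]{Ho}, with kernels truncated near the diagonal. Recall that a nonnegative symbol $q$ of order $2m+2$ satisfies $\la q^ww,w\ra\ge-C\|w\|_{H^m}^2$, by the Fefferman--Phong inequality \cite{FP}.

\begin{lemma}\label{l:mult}
For each $s\ge2$ there is a symmetric operator
\[
A=\sum_{j=0}^sC_j\,\chi_j(r)(i\pa_t)^{2(s-j)+1}+A^c,\qquad C_0=1,\quad A^c\in\Psi_c^{2s+1},
\]
with the following properties. Each $\chi_j\ge0$ vanishes near $r_e$ and equals $1$ near $[r_+,\infty)$. The principal symbol of $A$ is $\chi_0\sa_0$, where $\sa_0H_pt>0$ on $\cC$. Finally,
\begin{equation}\label{pos}
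\la i[\cP,A]w,w\ra\ge-C\mathcal Y,\qquad
\mathcal Y=\|t^{\frac12}\cP w\|_{s-1}\big(\|t^{-\frac12}w\|_{s+1}+\|t^{\frac12}\cP w\|_{s-1}\big)+\|w\|_0^2 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: null covectors.} Let $\tau=-\xi(\pa_t)=-\xi_v$, and let $\xi_r$ be as in \eqref{dual}. The ingoing coordinate field $-\pa_r$ is null and future directed, with dual covector $-dv+a\sin^2\theta\,d\varphi$. Hence $\xi_r\ge0$ on $\cC_+$, and $\tau>0$ at the points of $\cC_+$ where $\xi_r=0$. For large $r$ we have $\xi_r\le3\tau$ on $\cC_+$.

On $\cC$, $H_p$ is a positive multiple $\vartheta$ of the Hamilton field of \eqref{dual}. Thus on $\cC_+$
\begin{equation}\label{flow}
H_p\tau=0,\qquad H_p\xi_r=-2\vartheta\,\xi_r\big((r-M)\xi_r-2r\tau\big).
\end{equation}
Also $H_pr<0$ on $\cC_+$ for $r<r_+$, because $-r$ is a time function there.

\emph{Step 2: the symbols.} Choose
\[
0<b_0<\dots<b_s<\frac{r_e-M}{2r_e}<\frac14,\qquad r_e<r_s<\dots<r_0<r_0'<\dots<r_s'<r_+ .
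\]
Let $\chi_j=0$ for $r\le r_j$, $\chi_j=1$ for $r\ge r_j'$, and $\chi_j'>0$ in between. Let $f_j(y)$ be smooth, constant for $y\le0$, equal to $y$ for $y\ge b_j$, and such that $f_j''>0$ on $(0,b_j)$. Since $(f_j-yf_j')'=-yf_j''$, we have $f_j-yf_j'>0$ for $y<b_j$. In particular $f_j>0$. Define
\[
F_j=\xi_rf_j(\tau/\xi_r)\quad\text{if }\xi_r>0,\qquad F_j=\tau\quad\text{if }\tau>\max(0,b_j\xi_r).
\]
By Step 1, $F_j$ is smooth and positive near $\cC_+$, and equals $\tau$ there for large $r$.

Put $s_j=s-j$. Let $\sa_j$ be a real, odd, homogeneous symbol of degree $2s_j+1$ that equals $F_j^{2s_j+1}$ near $\cC_+$. We take it equal to $\tau^{2s_j+1}$ wherever $F_j=\tau$, and also outside a small conic neighbourhood of $\cC$. Let $O_j\subset\cC$ be the union of
\[
\cC_+\cap\big(\{r_j<r<r_j'\}\cup\{r>r_j,\ \tau<b_j\xi_r\}\big)
\]
and its negative, and let $K_j$ be its closure. Then $r$ is bounded on $K_j$, and $K_j\subset O_{j+1}$.

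On $\cC_+\cap\{\tau<b_j\xi_r\}$ we have $\pa F_j/\pa\xi_r=f_j-yf_j'>0$. There $H_p\xi_r<0$, by \eqref{flow} and the choice of $b_j$. Since $H_p(\chi_j\sa_j)$ is even in $\xi$, we conclude that
\begin{equation}\label{mono}
H_p(\chi_j\sa_j)\le0\ \text{ on }\cC,\qquad H_p(\chi_j\sa_j)<0\ \text{ on }O_j .
\end{equation}
Near each point of $\cC\setminus K_j$, the symbol $\chi_j\sa_j$ is either $0$ or $\tau^{2s_j+1}$.

\emph{Step 3: quantization.} Let $A_j$ be the sum of $\chi_j(i\pa_t)^{2s_j+1}$ and the quantization of $\chi_j(\sa_j-\tau^{2s_j+1})$. As $\pa_t$ commutes with $\cP$, the microsupport of $[\cP,A_j]$ meets $\cC$ only in $K_j$.

For $1\le j\le s$, let $E_j\in\Psi_c^{s_j+1}$ have a real homogeneous symbol $e_j$ with $\operatorname{supp}e_j\cap\cC\subset O_j$ and $e_j\ne0$ on $K_{j-1}$. Put $E_0=E_{s+1}=0$. By \eqref{mono}, the function $-H_p(\chi_j\sa_j)-ce_j^2$ is nonnegative on $\cC$ for small $c>0$. Extend its restriction to $\cC$ to a symbol $q_j\ge0$, using a homogeneous retraction onto $\cC$ and a cutoff. Since $dp\neq0$ on $\cC$,
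\[
-H_p(\chi_j\sa_j)=q_j+ce_j^2-m_jp
\]
for a real symbol $m_j$ of order $2s_j$.

The Weyl symbol of $\cP$ is $-p$ modulo order zero. Commutators and symmetrized products have no term one order below the principal one. Hence
\[
i[\cP,A_j]=q_j^w+cE_j^2+\Re(m_j^w\cP)+R_j,\qquad R_j\in\Psi_c^{2s_j}.
\]
The microsupports of $q_j^w$ and $R_j$ meet $\cC$ only in $K_j$. Let $\Theta_j\in\Psi_c^0$ be microlocally the identity on them, and microsupported very close to them. The Fefferman--Phong inequality, applied to $\Theta_jw$, gives
\[
\la(q_j^w+R_j)w,w\ra\ge-C\|\Theta_jw\|_{s_j}^2-C\|w\|_0^2 .
\]
For $j<s$, at each point of the microsupport of $\Theta_j$ either $\cP$ or $E_{j+1}$ is elliptic, and $E_{j+1}$ has order $s_j$. Therefore
\[
\|\Theta_jw\|_{s_j}\lesssim\|E_{j+1}w\|+\|\cP w\|_{s-1}+\|w\|_0 .
\]
For $j=s$ this is trivial. Since $m_j$ has order at most $2s$, we also have $|\la m_j^w\cP w,w\ra|\lesssim\mathcal Y$. Altogether
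\[
\la i[\cP,A_j]w,w\ra\ge c\|E_jw\|^2-C\|E_{j+1}w\|^2-C\mathcal Y .
\]
The operator $A=\sum C_jA_j$, with $1=C_0\ll C_1\ll\dots\ll C_s$, satisfies \eqref{pos}.
\end{proof}

\subsection{The energy estimate}
Let $h^{\mu\nu}$ be real and symmetric, and write $h\pa^2=h^{\mu\nu}\pa_\mu\pa_\nu$ and $h^{uu}=h^{\mu\nu}u_\mu u_\nu$. Assume that
\begin{equation}\label{hyp}
|\pa^{\le1}h|\le\eta\,t^{-1}\sigma^{-\frac14},\qquad |\tpa h|+|\pa^{\le1}h^{uu}|\le\eta\,t^{-1}.
\end{equation}
Define
\[
\|\psi\|_{X^s}=\|t^{-\frac32}\pa^{\le s}\pa\psi\|+\|t^{-\frac32}\sigma^{-\frac14}\tpa\pa^{\le s}\psi\|.
\]
The identity $\pa_\mu=u_\mu\pa_t+\tpa_\mu$ gives
\begin{equation}\label{hdec}
h\pa^2=h^{uu}\pa_t^2+h^{\mu\nu}\big(u_\mu\tpa_\nu\pa_t+\tpa_\mu\pa_\nu\big),\qquad
\|t^{-\frac12}h\pa^2\pa^\alpha\psi\|\lesssim\eta\|\psi\|_{X^{|\alpha|+1}} .
\end{equation}
Let $m$ be bounded and vanish near $r=r_e$, with $|\pa m|\lesssim\sigma^{1/4}$. For real admissible $W$ we have
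\[
\int m\,h\pa^2W\,\pa_tW=\int\tfrac12\pa_t(mh^{\mu\nu})\pa_\mu W\pa_\nu W-\pa_\mu(mh^{\mu\nu})\pa_\nu W\pa_tW .
\]
Substituting $\pa_\mu=u_\mu\pa_t+\tpa_\mu$ and using \eqref{hyp}, we get
\begin{equation}\label{hibp}
\Big|\int m\,h\pa^2W\,\pa_tW\Big|\lesssim\eta\int t^{-1}\big(|\pa W|^2+\sigma^{-\frac12}|\tpa W|^2\big).
\end{equation}

\begin{proposition}\label{p:energy}
Let $s\ge n_0+2$, and let \eqref{hyp} hold with $\eta$ small depending on $s$. Let $h,\psi,f,f'$ be admissible and supported in $\mathcal J$, with $\cL\psi=f+f'$. Assume that the norms below are finite for all $s$. Then
\begin{equation}\label{energy}
\|\psi\|_{X^s}+\|t^{-1}\psi\|_{LE^{s-n_0-1}}\lesssim\cF+\|t^{-1}f'\|_{LE^{*,s+n_0+1}},
\end{equation}
where $\cF=\sum_{|\alpha|\le s}\|t^{-\frac12}(\pa^\alpha f+h\pa^2\pa^\alpha\psi)\|$.
\end{proposition}

\begin{proof}
Until Step 6 we take $f'=0$. Put $w=\psi/t$ and $\cN=[\cP,t]$, a first order operator with principal symbol $iH_pt$. Then
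\[
t^{-1}\cP\psi=\cP w+t^{-1}\cN w .
\]
Let $\cX=\|\psi\|_{X^s}$ and $\cX_-=\|t^{-\frac12}\pa^{\le s-1}\pa w\|$. By \eqref{hardy}, we may replace $\psi$ by $w$ and $t^{-3/2}$ by $t^{-1/2}$ in the definition of $\cX$.

The operator $\cP$ is $\cL$ times a positive function in $S^Z(1)$ whose gradient is in $S^Z(r^{-1})$. We absorb this function into $h$. The Leibniz rule and \eqref{hdec} then give
\begin{gather}
\pa^\alpha(t^{-1}\cP\psi)=-h\pa^2\pa^\alpha w+g_\alpha,\qquad\|t^{\frac12}g_\alpha\|\lesssim\cF+\eta\cX\qquad(|\alpha|\le s),\label{ga}\\
\|t^{-\frac12}\pa^{\le s-1}\cP\psi\|\lesssim\cF+\eta\cX,\qquad\|t^{\frac12}\pa^{\le s-1}\cP w\|\lesssim\cF+\eta\cX+\cX_- .\label{Pw}
\end{gather}
With $A$ from Lemma \ref{l:mult},
\begin{equation}\label{ident}
2\Im\la t^{-1}\cP\psi,Aw\ra=\la i[\cP,A]w,w\ra+2\Im\la t^{-1}\cN w,Aw\ra .
\end{equation}
To justify this and later integrations by parts, insert a cutoff in $t/T'$ and let $T'\to\infty$, using the finiteness assumption. We call a quantity an \emph{error} if it is bounded by a constant times
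\[
(\cF+\eta\cX+\cX_-)(\cF+\cX)+\|w\|_0^2 .
\]
By \eqref{Pw}, $\mathcal Y$ is an error.

\emph{Step 1: the left side of \eqref{ident} is an error.} Write $A^c=\sum_{|\alpha|=s}(\pa^\alpha)^*A'\pa^\alpha+A''$, with $A'\in\Psi_c^1$ symmetric and $A''\in\Psi_c^{2s}$. The contribution of $A''$ is an error by \eqref{Pw}. In the other terms, including the differential ones, move $\pa^\alpha$ or $\pa_t^{s-j}$ to the first factor and use \eqref{ga}. The $g_\alpha$ contribute errors. What remains, with $W=\pa^\alpha w$, is of the form
\[
\int\chi_j\,h\pa^2W\,\pa_tW\qquad\text{or}\qquad\Im\la h\pa^2W,A'W\ra .
\]
The first is $O(\eta\cX^2)$ by \eqref{hibp}. Up to $O(\eta\cX^2)$, the second equals $\frac12\la i[\pa_\mu h^{\mu\nu}\pa_\nu,A']W,W\ra$. Now $[\pa,A']\in\Psi_c^1$, and $\|[h,A']\|_{L^2\to L^2}\lesssim\|h\|_{C^1}$ by the Calder\'on commutator estimate \cite{CM}. Apply these on time slabs of unit length, where $\|h\|_{C^1(r\le R)}\lesssim\eta/t$. This again gives $O(\eta\cX^2)$.

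\emph{Step 2: the last term of \eqref{ident}.} Let $z=t^{-1/2}w$. Take a partition $1=\zeta_1(r)^2+\zeta_2(r)^2$, with $\zeta_1$ compactly supported and $\zeta_2$ supported far out, where $A$ is differential. Commutators with $t^{-1/2}$ and $\zeta_i$ have lower order. So, up to errors, the term equals $2\sum_i\Im\la\cN z_i,Az_i\ra$ with $z_i=\zeta_iz$. By \eqref{Pw}, $\|\pa^{\le s-1}\cP z_i\|^2$ is an error.

For $i=1$ the principal symbol of this form is $\chi_0\sa_0H_pt$. Since $\sa_0H_pt>0$ on $\cC$, for bounded $r$ we have
\[
\chi_0\sa_0H_pt+C\chi_0p^2|\xi|^{2s-2}\ge c\chi_0|\xi|^{2s+2}.
\]
Fix $r_0'<\bar r<r_+$. By the sharp G\aa rding inequality, the form is at least $c\|z_1\|^2_{H^{s+1}(r\ge\bar r)}$ minus errors. Here we use $\|z_1\|_{H^{s+1/2}}^2\lesssim\cX_-\cX$.

For $i=2$ the form equals $2\|\pa_t^{s+1}z_2\|^2+o(1)\|\pa^{s+1}z_2\|^2$ up to errors, where $o(1)$ is small if $\zeta_2$ is supported far enough out. By Plancherel's theorem,
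\[
\|\pa^{s+1}z_2\|\lesssim\|\pa_t^{s+1}z_2\|+\|\pa^{s-1}\Box z_2\|.
\]
Here we may replace $\Box$ by $\cP$, at the cost of $o(1)\|\pa^{s+1}z_2\|+C\cX_-$.

Together with Step 1 and \eqref{pos}, this shows that $\|t^{-\frac12}\pa^{\le s}\pa w\|^2_{L^2(r\ge\bar r)}$ is an error.

\emph{Step 3: the region $r\le\bar r$.} Fix $\bar r<\bar r'<r_+$. For $r_e\le r\le\bar r'$ the covector $dr$ is uniformly timelike for $G+h$. By \eqref{ga},
\[
(\cP+h\pa^2)\pa^\alpha w=g_\alpha+O(|\pa^{\le s+1}w|)
\]
there. Use the multiplier $t^{-1}e^{C'r}\chi(r)\nabla r$, with $C'$ large and $\chi$ cutting off between $\bar r$ and $\bar r'$. The flux through $r=r_e$ has a favourable sign. The resulting energy inequality bounds $\|t^{-\frac12}\pa^{\le s}\pa w\|^2_{L^2(r\le\bar r)}$ by the same quantity over $\bar r\le r\le\bar r'$, plus errors. Thus $\|t^{-\frac12}\pa^{\le s}\pa w\|^2$ is an error.

\emph{Step 4: tangential derivatives.} We use a ghost weight, as in \cite{Al}. Let $\Theta(\sigma)$ be nonincreasing, with $\Theta'=-\sigma^{-1/2}$ for $\sigma\le\frac14$ and $\Theta=0$ for $\sigma\ge\frac12$. For $W=\pa^\alpha w$,
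\[
\int\cP W\,\Theta\,\pa_tW=\frac12\int t^{-1}\Theta'\,|\tpa W|^2+O\big(\|t^{-\frac12}\pa W\|^2\big).
\]
Indeed $d\Theta=t^{-1}\Theta'(du-\sigma dt)$, and $\sigma^{-1/2}r^{-1+\delta}\lesssim1$ on the support of $\Theta$. On that support, \eqref{ga} gives
\[
\cP W=-h\pa^2W+g_\alpha+O\big(t^{-1}(|\pa^{\le s}\pa w|+|w|/r)\big).
\]
Applying \eqref{hibp} with $m=\Theta$, and taking $\eta$ small, we obtain
\begin{equation}\label{ghost}
\cX\lesssim\|t^{-\frac12}\pa^{\le s}\pa w\|+\cF .
\end{equation}
In this estimate $\cF$ may be computed over $\sigma\le\frac12$ only.

\emph{Step 5: lower order terms.} Steps 3 and 4 show that $\cX^2$ is an error, so $\cX\lesssim\cF+\cX_-+\|w\|_0$ for small $\eta$. By interpolation, $\cX_-\le\theta\cX+C_\theta\|t^{-\frac12}\pa w\|$ for any $\theta>0$. By \eqref{lew} and \eqref{Pw},
\[
\|t^{-\frac12}\pa w\|+\|w\|_0\lesssim\|t^{-\frac12}\pa^{\le n_0}\cP\psi\|\lesssim\cF+\eta\cX .
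\]
Choosing first $\theta$ and then $\eta$ small gives $\cX\lesssim\cF$. The $LE$ bound in \eqref{energy} follows from \eqref{lew} and \eqref{Pw}.

\emph{Step 6: the source $f'$.} Let $\psi'$ be the forward solution of $\cL\psi'=f'$. Use \eqref{lew}, and \eqref{ghost} with $h=0$, noting that $r\approx t$ for $\sigma\le\frac12$. This bounds $\|\psi'\|_{X^{s+1}}+\|t^{-1}\psi'\|_{LE^{s+1}}$ by the last term in \eqref{energy}. Now apply the case $f'=0$ to $\psi-\psi'$. By \eqref{hdec}, $\cF$ changes by $O(\eta\|\psi'\|_{X^{s+1}})$.
\end{proof}

\section{Pointwise estimates for the linear equation}

\subsection{The Minkowski fundamental solution}
Let $\Box^{-1}$ be the forward solution operator on $\R^{1+3}$. Suppose $f$ is supported in $u\ge1$ and $|f|\le\mathsf f(t,\rs)$. Positivity of the fundamental solution gives
\begin{equation}\label{rad}
\rs\,|\Box^{-1}f|\lesssim\int_1^u\!\!\int_u^{t+\rs}\rs'\,\mathsf f(t',\rs')\,dv'du',\qquad u'=t'-\rs',\quad v'=t'+\rs'.
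\end{equation}

\begin{lemma}\label{l:mink}
The following bounds hold.
\begin{itemize}
\item[(a)] If $\mathsf f=\la\rs\ra^{-3+\delta}u^\gamma$ with $\gamma\ge-1$, then $|\Box^{-1}f|\lesssim\rs^{-1}u^{\gamma+2\delta}$.
\item[(b)] If $\mathsf f=\rs^{-2}u^{-3/2}\mathbf 1_{\sigma\le1/2}$, then $|\Box^{-1}f|\lesssim\ell/t$.
\item[(c)] If $\mathsf f=\rs^{-2}t^{-1+\delta}u^{-1}$, then $|\Box^{-1}f|\lesssim t^{-1}u^{-1+2\delta}$ for $\rs\gtrsim1$.
\end{itemize}
\end{lemma}

\begin{proof}
In (a) the inner integral in \eqref{rad} is $O(\la u-u'\ra^{-1+\delta}u'^\gamma)$. In (b) it is $O(u'^{-3/2}\log\frac{t+\rs}{t-\rs})$, since $\rs'\approx v'$. Integrating in $u'$ gives both claims.

In (c) the integrand is $O(u'^{-1}v'^{-1+\delta}(v'-u')^{-1})$. The parts $u'\le u/2$ and $u'\ge u/2$ are bounded respectively by
\[
\log(eu)\int_u^{t+\rs}v'^{-2+\delta}dv'\qquad\text{and}\qquad u^{-1}\int_u^{t+\rs}v'^{-1+\delta}\log\frac{v'-u/2}{v'-u}\,dv'.
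\]
For $\rs\gtrsim1$ both are $O(u^{-1+2\delta}\min(1,\rs/u))$, and $\min(1,\rs/u)\approx\rs/t$.
\end{proof}

\subsection{Improved bounds for derivatives}
The next lemma is a pointwise form of estimates in \cite{KS,MTT,LT3}.

\begin{lemma}\label{l:der}
Let $m$ be a product of powers of $t,r,u,\ell$, and let $w$ be admissible. If $|w|_{k+n}\le m$ and $|\cL w|_{k+n}\le m/(r\lambda)$ on $\D$, then $|\pa^jw|_k\lesssim m\lambda^{-j}$ for $j=1,2$. The same holds with $\Box$ in place of $\cL$.
\end{lemma}

\begin{proof}
Consider $\Box$ first. By commutation we may take $k=0$. Substituting $t\pa_t=S-\rs\pa_{\rs}$ gives
\begin{equation}\label{ode}
\Box w=\pa_{\rs}\Big[\Big(1-\frac{\rs^2}{t^2}\Big)\pa_{\rs}w+\frac2{\rs}w+\frac{2\rs}{t^2}Sw\Big]+O\big(r^{-2}|Z^{\le2}w|\big).
\end{equation}
Fix $t$ and $\omega$, and consider the radial interval of length $\lambda/4$ going outward from the given point. On it the weights are comparable, $1-\rs^2/t^2\approx\lambda/r$, and the bracket varies by $O(m/r)$. By the mean value theorem, $|\pa_{\rs}w|\lesssim m/\lambda$ at some point of the interval, and hence at all of its points. The other derivatives are recovered from $\Omega w$ and $t\pa_tw=Sw-\rs\pa_{\rs}w$. This proves the case $j=1$.

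Expanding \eqref{ode} now gives $(\lambda/r)|\pa_{\rs}^2w|\lesssim m/(r\lambda)$. The remaining second derivatives are recovered in the same way as before.

For $\cL$, \eqref{diff} gives $|\Box w|_{k+n}\lesssim mr^\delta/(r\lambda)$, with a smaller $n$. The case of $\Box$, with weight $mr^\delta$, yields $|\pa w|_{k+n}\lesssim mr^\delta/\lambda$. Using \eqref{diff} again we get $|\Box w|_{k+n}\lesssim m/(r\lambda)$, and the case of $\Box$ applies with weight $m$.
\end{proof}

\subsection{Decay on Kerr}

\begin{proposition}\label{p:decay}
If $w$ is admissible and $|\cL w|_{k+n}\le r^{-2}t^{-1+\delta}u^{-1}$, then
\[
|w|_k\lesssim t^{-1}u^{-1+4\delta},\qquad|\pa w|_k\lesssim r^{-1}u^{-2+4\delta}.
\]
\end{proposition}

\begin{proof}
We suppress the number of vector fields, which drops by a fixed amount at each step. The right side of \eqref{leZ} is $O(1)$, so Sobolev embedding in $(\rs,\omega)$ gives $|\pa w|\lesssim1/r$. Integrating inward from $u=1$, we obtain
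\begin{equation}\label{ind}
|w|\lesssim t^{-1}u^\gamma
\end{equation}
with $\gamma=1+\delta$. We claim that if \eqref{ind} holds with some $\gamma\ge-1+\delta$, then it holds with $\gamma'+4\delta$, where $\gamma'=\max(\gamma-1,-1)$. Three applications give the bound for $w$, and Lemma \ref{l:der} gives the bound for $\pa w$.

Assume \eqref{ind}. Lemma \ref{l:der} gives $|\pa w|\lesssim r^{-1}u^{\gamma-1}$. Let $\zeta(r)$ vanish near $r_e$ and equal $1$ for $r\ge r_+$. By \eqref{diff}, $|\Box(\zeta w)|\lesssim r^{-3+\delta}u^{\gamma'}$. Put $\nu=\gamma'+2\delta$. Using Lemma \ref{l:mink}(a) for $r\ge r_+$, \eqref{ind} for $r\le r_+$, and then Lemma \ref{l:der}, we find
\[
|w|\lesssim r^{-1}u^\nu,\qquad|\pa w|\lesssim r^{-1}\lambda^{-1}u^\nu .
\]
This proves the claim for $\rs\ge t/4$.

Let $\chi$ be a smooth function of $t/T$ and $\rs/t$. We take it equal to $1$ on $\{T/2\le t\le4T,\ \rs\le t/2\}$ and supported in $\{t\approx T,\ \rs\le3t/4\}$. On its support,
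\[
|\pa_tw|\lesssim T^{-1}(|Sw|+r|\pa w|)\lesssim r^{-1}T^{\nu-1}.
\]
Hence $|[\Box,\chi]w|\lesssim r^{-1}T^{\nu-2}$. Since $\chi$ is radial, \eqref{Lform} gives $|[\cL-\Box,\chi]w|\lesssim r^{-3+\delta}T^{\nu-1}$. Altogether $|\cL(\chi w)|\lesssim r^{-2}T^{\nu-1}$. The right side of \eqref{leZ} for $\chi w$ is therefore $O(T^{\nu-\frac12+\delta})$.

In the variables $(\log t,\log(\rs/t),\omega)$ the first two coordinate fields are $S$ and $\rs\pa_{\rs}$. Sobolev embedding on a small box $\mathcal Q$ in these variables gives, for $T\le t\le2T$ and $\rs\le t/4$,
\[
|w|\lesssim T^{-\frac12}r^{-\frac32}\sum_{i,l\le1,\ j\le2}\|(\rs\pa_{\rs})^l\Omega^jS^iw\|_{L^2(\mathcal Q)}\lesssim T^{-\frac12}r^\delta\,T^{\nu-\frac12+\delta}\lesssim T^{\nu-1+2\delta}.
\]
This completes the proof of the claim.
\end{proof}

\section{The bootstrap argument}

We now prove Theorem \ref{thm1}. Fixed multiples of $\delta$ will appear, and we rename $\delta$ at the end. The parameters are chosen in this order: $\delta$, a large integer $m_0$, an integer $N\gg m_0+k$, and finally $\epsilon$. Put $N_1=N-m_0$. The data are assumed small in $H^{N'+1}\times H^{N'}$ with $N'\gg N$, and $N'$ is the integer of the theorem.

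Multiply all nonlinear terms in \eqref{sys} by $\chi(t/T)$, where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. The new system satisfies (A1)--(A3) uniformly in $T$. Its solution is supported in $\mathcal J$, solves \eqref{sys} for $t\le T$, and solves the linear equation for $t\ge2T$. On $[t_0,t_0+1]$ it is $O(\epsilon)$ by the local theory.

We multiply this solution by a cutoff that vanishes near $t_0$ and equals $1$ for $t\ge t_0+1$, and call the result $\phi$. It is admissible. Since $\Lambda-1\in S^Z(\sigma)$, it satisfies
\begin{equation}\label{eq}
\cL\phi=\cB+\cR+f_0,\qquad\cB=\chi(t/T)\,\chi(4\sigma)\,B[\Pi\pa_t\phi,\Pi\pa_t\phi],\qquad\cR=Q-h\pa^2\phi .
\end{equation}
Here $h=\chi(t/T)\Lambda H[\phi]$, and $Q$ is a new expression of the form (A3). The term $f_0$ is supported in $t\le t_0+1$, and is $O(\epsilon)$ with as many derivatives as we need. Define
\[
\mathcal A(T)=\sum_{j=0}^2\sup_{\D}\ t\,\ell^{-1}\lambda^j|\pa^j\phi|_{N_1}.
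\]
We shall show that, for small $\eta\ge\epsilon$,
\begin{equation}\label{boot}
\mathcal A(T)\le\eta\quad\Longrightarrow\quad\mathcal A(T)\le C(\epsilon+\eta^2),
\end{equation}
with $C$ independent of $T$.

This implies global existence. Indeed, the set of $T$ for which the truncated system has a global smooth solution is open, by continuous dependence on $[t_0,3T]$. On this set $\cL\phi$ is smooth, compactly supported and continuous in $T$. By Proposition \ref{p:decay} and Lemma \ref{l:der}, $\mathcal A$ is finite and continuous there. By \eqref{leZ} and \eqref{ghost}, all the energy norms below are finite as well. For $T\le t_0/2$ the system is linear and $\mathcal A\lesssim\epsilon$.

Take $\eta$ to be a large multiple of $\epsilon$. The bound $\mathcal A\le\eta$ passes to limits in $T$ and makes the solution small in $C^2$, which excludes breakdown. By \eqref{boot} it therefore holds for all $T$, and we let $T\to\infty$.

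\subsection{The good components}

\begin{lemma}\label{l:good}
Suppose that $|\pa^j\phi|_{k+n}\lesssim\eta\,t^{-1+\delta}\lambda^{-j}$ for $j\le2$. Then
\begin{equation}\label{RB}
|\cR|_k\lesssim\eta^2r^{-2}t^{-1+3\delta}u^{-1},\qquad|\cB|_k\lesssim\eta^2r^{-2}u^{-2+6\delta},
\end{equation}
and $|\pa(\Pi\phi)|_k\lesssim\eta\,t^{-1}u^{-1+3\delta}$ for $\sigma\le\frac12$.
\end{lemma}

\begin{proof}
By \eqref{good}, $\tpa\phi$ and $\sigma\pa\phi$ are $O(\eta t^{-1+\delta}/r)$, while $\tpa\pa\phi$ and $\sigma\pa^2\phi$ are $O(\eta t^{-1+\delta}/(r\lambda))$. In view of (A1), (A3) and \eqref{hdec}, every term of $\cR$ is $O(\eta^2t^{-2+3\delta}/(r\lambda))$. This is the first bound in \eqref{RB}.

For the good components we integrate along outgoing rays, following \cite{L90}. Let $W=(\Pi\phi)_\beta$ with $|\beta|\le k$. Then
\[
L\Lb(\rs W)=\rs^{-1}\Delta_{\Sp}W-\rs\,\Box W .
\]
We have $\Pi\cB=0$, and $[\Box,\Pi]\phi$ is $O(r^{-2}|\Omega^{\le1}\phi|)$. Using \eqref{diff}, we get for $\sigma\le\frac34$
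\begin{equation}\label{transp}
|L\Lb(\rs W)|\lesssim t^{-1}|\phi|_{k+n}+t^{-1+\delta}|\pa\phi|_{k+n}+t\,|\cR+f_0|_k\lesssim\eta\,t^{-2+3\delta}.
\end{equation}
Integrate from $\sigma=\frac34$, where $t\approx u$ and $|\Lb(\rs W)|\lesssim\eta u^{-1+\delta}$, or from $t=t_0$, where $W=0$. This gives $|\Lb(\rs W)|\lesssim\eta u^{-1+3\delta}$. Since
\begin{equation}\label{dW}
r|\pa W|\lesssim|\Lb(\rs W)|+|W|+r|\tpa W|,
\end{equation}
the bound for $\pa(\Pi\phi)$ follows. It implies the bound for $\cB$.
\end{proof}

\subsection{High order bounds}
Assume $\mathcal A(T)\le\eta$. By Lemma \ref{l:good} and \eqref{good}, with up to $N_1-n$ vector fields applied,
\begin{equation}\label{low}
|\phi|+\lambda|\pa\phi|\lesssim\frac{\eta\ell}t,\qquad|\tpa\phi|\lesssim\frac\eta t,\qquad|\tpa\pa\phi|+\sigma|\pa^2\phi|\lesssim\frac\eta{t\lambda},\qquad|\Pi\pa_t\phi|\mathbf 1_{\sigma\le\frac12}\lesssim\frac\eta t .
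\end{equation}
In particular $h$ satisfies \eqref{hyp}, with $C\eta$ in place of $\eta$.

For $|I|\le N$, apply Proposition \ref{p:energy} to $\Gamma^I\phi$. We take
\[
s=s_I:=N+n_0+2-|I|,\qquad f=\hat\Gamma^I\cL\phi,
\]
and let $f'$ be the commutator \eqref{comm}. Then
\[
\|t^{-1}f'\|_{LE^{*,s_I+n_0+1}}\lesssim\sum_{|J|\le|I|-\kappa}\|t^{-1}\Gamma^J\phi\|_{LE^{s_I+n_0+2}},
\]
and $s_I+n_0+2\le s_J-n_0-1$ by the choice of $\kappa$. Induction on $|I|$ gives
\[
\cX:=\sum_{|I|\le N}\|\Gamma^I\phi\|_{X^{s_I}}\lesssim\sum_{|I|\le N,\ |\alpha|\le s_I}\big\|t^{-\frac12}\big(\pa^\alpha\hat\Gamma^I\cL\phi+h\pa^2\pa^\alpha\Gamma^I\phi\big)\big\| .
\]

Expand the right side with \eqref{eq}, \eqref{hdec} and \eqref{good}. The term in which all vector fields fall on $\pa^2\phi$ cancels. In each remaining product, all factors but one have order at most $N/2+n\le N_1-n$, and so obey \eqref{low}. The last factor is $\pa\phi_\beta$, $\tpa\phi_\beta$ or $\phi_\beta$, where $\beta=(\alpha,I)$ satisfies $|I|\le N$ and $|\alpha|\le s_I$. The coefficients are as follows.
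\begin{itemize}
\item $\pa\phi_\beta$ is multiplied by $\chi(4\sigma)\Pi\pa_t\phi$, $\tpa\phi$, $\sigma\pa\phi$, $\sigma\phi$ or $\phi\,\pa\phi$. These are $O(\eta/t)$.
\item $\tpa\phi_\beta$ is multiplied by $\phi$ or $\pa\phi$. These are $O(\eta t^{-1}\sigma^{-1/4})$.
\item $\phi_\beta$ is multiplied by $\sigma\pa^2\phi$, $\tpa\pa\phi$, $r^{-1}\pa\phi$ or $\pa\phi\,\pa\phi$. These are $O(\eta/(t\lambda))$.
\end{itemize}
With \eqref{hardy} we obtain $\cX\lesssim\epsilon+\eta\cX$, so $\cX\lesssim\epsilon$. By \eqref{hardy} and Sobolev embedding on unit boxes,
\begin{equation}\label{poly}
|\phi|_{N-3}\lesssim\epsilon\,t^{5/2}.
\end{equation}

The exponent in \eqref{poly} does not depend on $N$, so we can recover lost derivatives by interpolation. Let $g=\pa^j\phi_\beta$ with $|\beta|\le N_1$ and $j\le2$, and let $\mathsf m=\eta t^{-1}\ell\lambda^{-j}$. Then
\[
|g|\lesssim\mathsf m,\qquad |Z^{\le K}g|\lesssim\mathsf m\,t^6,\qquad K=\lfloor(m_0-5)/2\kappa\rfloor .
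\]
From each point with $u\ge2$, each $Z$ can be followed for unit time, forward or backward, within $\D$ and with comparable weights. Landau's inequality on these curves shows that the numbers $M_i=\sup|Z^{\le i}g|/(\mathsf m\,t^{6i/K})$ satisfy $M_i^2\lesssim M_{i-1}M_{i+1}$. Hence $M_i\lesssim1$ for all $i\le K$. For any fixed $n$, a large enough $m_0$ therefore gives
\begin{equation}\label{lossy}
|\pa^j\phi|_{N_1+n}\lesssim\eta\,t^{-1+\delta}\lambda^{-j},\qquad j\le2 .
\end{equation}

\subsection{Sharp decay}\label{s:sharp}
By \eqref{lossy}, the bounds \eqref{RB} hold with $k=N_1+n$, where $n$ is large enough to cover the losses below. We again suppress the order.

Let $\Psi=\Box^{-1}\cB$. We claim that
\begin{equation}\label{Psi}
|\Psi|\lesssim\eta^2\frac\ell t,\qquad|\pa\Psi|\lesssim\eta^2\frac\ell{tu}.
\end{equation}
The first bound is Lemma \ref{l:mink}(b). For $\rs\ge t/4$ the second follows from Lemma \ref{l:der}. For $\rs<t/2$ we have $\Box\Psi=0$, and $\Box+Ct^{-2}S^2$ is elliptic when $C$ is large. The interior gradient estimate at scale $t$ then bounds $t|\pa\Psi|$, for $\rs\le t/4$, by the supremum of $|\Psi|+|S^2\Psi|$ nearby. This proves \eqref{Psi}.

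By \eqref{RB}, \eqref{diff} and \eqref{Psi},
\[
|\cL(\phi-\Psi)|=|\cR+f_0-(\cL-\Box)\Psi|\lesssim(\epsilon+\eta^2)\,r^{-2}t^{-1+3\delta}u^{-1}.
\]
Proposition \ref{p:decay}, with $3\delta$ in place of $\delta$, gives
\begin{equation}\label{rem}
|\phi-\Psi|\lesssim(\epsilon+\eta^2)\,t^{-1}u^{-1+12\delta},\qquad|\pa(\phi-\Psi)|\lesssim(\epsilon+\eta^2)\,r^{-1}u^{-2+12\delta}.
\end{equation}
Thus $|\phi|\lesssim(\epsilon+\eta^2)\ell/t$. Also $|\cL\phi|\lesssim(\epsilon+\eta^2)r^{-2}u^{-1}$ by \eqref{RB}. Lemma \ref{l:der} with $m=\ell/t$ now proves \eqref{boot}.

The first two bounds in \eqref{bounds} follow from \eqref{Psi} and \eqref{rem}. For $\sigma\ge\frac12$ the third follows from $\mathcal A\lesssim\epsilon$. Near the cone, the bound $\mathcal A\lesssim\epsilon$ improves \eqref{transp} to
\begin{equation}\label{transp2}
|L\Lb(\rs W)|\lesssim\epsilon\big(t^{-2}\ell+t^{-2+3\delta}u^{-1}\big).
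\end{equation}
Integrating as before gives $|\Lb(\rs W)|\lesssim\epsilon/u$, and \eqref{dW} gives the third bound. This proves Theorem \ref{thm1}.\qed

\section{The asymptotics}

We now prove Theorem \ref{thm2}. Here $T=\infty$ and $\eta\approx\epsilon$.

\subsection{The leading term}
By \eqref{transp2}, $\Lb(\rs\Pi\phi)$ converges along outgoing rays, locally uniformly in $(u,\omega)$. Also $|L(\rs\Pi\phi)|\lesssim\epsilon\ell/t$. Hence $U$ exists and is continuous, and
\[
|U|\lesssim\epsilon/u,\qquad|\rs\Pi\pa_t\phi-U|\lesssim\epsilon\,t^{-1+3\delta}\quad\text{for }\sigma\le\tfrac12 .
\]
It follows that
\[
|\cB-\rs^{-2}b|\lesssim\epsilon^2\rs^{-2}t^{-1+3\delta}u^{-1}
\]
on all of $\{u\ge1\}\subset\R^{1+3}$. Indeed, for $\sigma\ge\frac14$ or $t\le t_0+1$ each term separately obeys this bound. By Lemma \ref{l:mink}(c) and \eqref{rem},
\[
\phi=\Box^{-1}(\rs^{-2}b)+O(\epsilon\,t^{-1}u^{-1+12\delta}).
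\]
In the formula $\Box^{-1}f=-\frac1{4\pi}\int|x-y|^{-1}f(t-|x-y|,y)\,dy$, put $y=\rs'\omega'$ and $u'=t-\rs'-|x-y|$. Then $u'\le u$, and
\[
\frac{d\rs'}{|x-y|}=-\frac{du'}{t-u'-x\cdot\omega'} .
\]
This proves (i).

For (ii) we use $|b|\lesssim\epsilon^2u^{-2}$ and
\begin{equation}\label{ker}
\frac1{4\pi}\int_{\Sp}\frac{d\omega'}{t-u'-x\cdot\omega'}=\frac1{2\rs}\log\frac{u-u'+2\rs}{u-u'} .
\end{equation}
Let $r$ be bounded. By \eqref{ker}, the range $u'\ge u/2$ contributes $O(\epsilon^2t^{-2}\log t)$ to \eqref{asym}. For $u'\le u/2$ the kernel is $1/t+O(u'/t^2)$. Thus $\phi=c/t+O(\epsilon t^{-2+\delta})$.

Next fix $(u,\omega)$ and $u'<u$. The kernel, multiplied by $\rs/(4\pi\log t)$, concentrates at $\omega'=\omega$ with mass tending to $\frac12$. By \eqref{ker} its mass is $O(1+|\log(u-u')|)$, so dominated convergence gives the second claim.

Finally, $\Pi B_\infty=0$ gives $|\Pi(\omega)b(u',\omega')|\lesssim\epsilon^2u'^{-2}|\omega-\omega'|$, while $t-u'-x\cdot\omega'\ge\frac12\rs|\omega-\omega'|^2$. So $|\Pi\phi|\lesssim\epsilon/r$. Together with \eqref{bounds} for $\rs\le t/2$, this gives $|\Pi\phi|\lesssim\epsilon/t$.

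\subsection{The tail does not vanish}
Let $\phi^{\rm lin}$ solve $\Box_K\phi^{\rm lin}=0$ with the same data. Define $U^{\rm lin}$ from it as above, and put
\[
c_2=-\frac1{4\pi}\iint B_\infty[U^{\rm lin},U^{\rm lin}]\,d\omega\,du .
\]
After the initial cutoff, $\phi-\phi^{\rm lin}$ solves \eqref{eq} with the same $\cB$ and $\cR$, and with $f_0=O(\epsilon^2)$. The estimates of Section \ref{s:sharp} therefore hold for this difference with $\epsilon^2$ in place of $\epsilon$. In particular $|U-U^{\rm lin}|\lesssim\epsilon^2/u$, and so $c=c_2+O(\epsilon^3)$.

Suppose $B_\infty[\Pi\,\cdot,\Pi\,\cdot]\not\equiv0$. Choose $e\in V$ so that some component $q(\omega)$ of $B_\infty[\Pi e,\Pi e]$ is not identically zero. Choose $Y\in C^\infty(\Sp)$ with $\int qY^2\ne0$, and a nonzero $f\in C_c^\infty((0,1))$. For large $R$ let
\[
W=\rs^{-1}f(u-t_0+R)\,Y(\omega).
\]
It is supported where $|\rs-R-(t-t_0)|\le1$. By \eqref{Lform}, $|\cL W|\lesssim r^{-3+\delta}$, so $\|\cL W\|_{L^1L^2}\lesssim R^{-1+\delta}$.

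Let $W'$ be the solution of $\Box_KW'=0$ with the same data as $W$, and let $U'=\lim\rs\pa_tW'$. By \eqref{drs1} and Duhamel's formula, $\sup_t\|\pa(W'-W)\|_{L^2}\lesssim R^{-1+\delta}$. Fatou's lemma gives
\[
\|U'-f'(u-t_0+R)Y\|_{L^2(du\,d\omega)}\lesssim R^{-1+\delta}.
\]
Hence $\iint q\,U'^2\ne0$ for large $R$, and $c_2\ne0$ for the data of $eW'$. These data are supported in $\rs\le R$. This proves (iii) for $R_0\ge R$.\qed

\end{document}
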